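\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}\newcommand{\cA}{\mathcal A}\newcommand{\sL}{\mathscr L}
\newcommand{\B}{\mathfrak B}\newcommand{\X}{\mathsf X}\newcommand{\PP}{\mathsf P}
\newcommand{\gw}{\mathfrak w}\newcommand{\ga}{\mathfrak a}\newcommand{\gm}{\mathfrak m}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Fr}{Fr}
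\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}

\title[Main conjectures for $\GL_N$]{$L$-functions of polarized representations of $\GL_N$:\\ the Iwasawa main conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove both divisibilities of the Iwasawa--Greenberg main conjecture, up to a power of $p$, in arbitrary rank. The first setting is the $\Z_p^{d+1}$-extension of a CM field of degree $2d$ and an essentially conjugate self-dual representation of $\GL_N$, with a parity condition on the signature when $N$ is even. The second is the cyclotomic extension of a totally real field and the $p$-adic $L$-function of Dimitrov, Januszewski and Raghuram. The main hypotheses are Panchishkin's condition and irreducibility in characteristic zero. No Euler system of cohomology classes is used.
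\end{abstract}
\maketitle

\section*{Introduction}

By the theorem of Mazur and Wiles, the zeros of the Kubota--Leopoldt $p$-adic $L$-function are accounted for by class groups. Greenberg \cite{Gr} conjectured the analogous statement, with Selmer groups, for every motive satisfying Panchishkin's condition. The analytic side of his conjecture is now available in all ranks: Dimitrov, Januszewski and Raghuram \cite{DJR} constructed it for $\GL_{2n}$ in the presence of a Shalika model, and Eischen, Harris, Li and Skinner \cite{EHLS} for unitary groups. The equality with the algebraic side, proved in rank one and two by Rubin \cite{Ru}, Kato \cite{Kato} and Skinner--Urban \cite{SU}, meets two obstacles in higher rank. No suitable Euler system is known, and one does not know that the relevant Eisenstein family is prime to its constant term. This article gets around both.

Fix an odd prime $p$, an isomorphism $\C\simeq\bar\Q_p$, and a large $p$-adic field $E$ with ring of integers $\cO$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, its Teichm\"uller part is $\omega$, uniformizers correspond to geometric Frobenius elements, and $V^*=V^\vee(1)$.

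Let $F$ be a totally real or CM field in which $p$ is unramified, with maximal totally real subfield $F^+$. If $F$ is CM we assume that the places above $p$ split in $F/F^+$. Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $F$ in the first case, and of its compositum with the anticyclotomic $\Z_p^{[F^+:\Q]}$-extension in the second. Put $\Lambda=\cO[[\Gamma]]$, and let $\Psi$ be the tautological character.

A de Rham representation $V$ of $G_F$ of dimension $N$ is \emph{Panchishkin} if for every $w\mid p$ it has a $G_{F_w}$-stable subspace $V_w^+$ accounting exactly for the positive Hodge--Tate weights, and the integers $a_w=\dim V_w^+$ satisfy $a_w+a_{\bar w}=N$. Let $D_V\in\Lambda[1/p]$ generate the characteristic ideal of $H^2$ of the Selmer complex \cite{Ne} of $V^*\otimes\Psi^{-1}$, with Greenberg's conditions at $p$ and the unramified ones elsewhere. We put $D_V=0$ if this module is not torsion. The module is dual to Greenberg's Selmer group of $V$ over the tower, extended as usual by the local invariants at $p$. For $\chi$ of finite order and sufficiently ramified at every $w\mid p$, put
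\[
\sL(V\otimes\chi)=\prod_{w\mid p}\epsilon(V_w^+\otimes\chi)^{-1}\cdot L(V\otimes\chi,0).
\]

\begin{theoremletter}\label{A}
Let $F$ be CM and let $V$ be attached to a regular algebraic cuspidal representation of $\GL_N(\A_F)$. Assume that:
\begin{enumerate}
\item $V^c\simeq V^*\otimes\psi\psi^c$ for an algebraic Hecke character $\psi$, and for some integers $j,a$ one has $\psi\psi^c=\varepsilon^j\omega^a$ on all inertia groups above $p$;
\item $V$ is absolutely irreducible and Panchishkin;
\item if $N$ is even, then $\sum_w[F_w:\Q_p](a_w-N/2)$ is even, the sum being over one place in each conjugate pair above $p$.
\end{enumerate}
Then there is a unique $\cL_V\in\cO_{\C_p}[[\Gamma]][1/p]$ such that $\cL_V(\chi)=\sL(V\otimes\chi)$ for all finite order $\chi$ outside a proper analytic subset, and
\[
\cL_V\in\C_p^\times\cdot\cO_{\C_p}[[\Gamma]]^\times\cdot D_V .
\]
\end{theoremletter}

No period appears because the infinity type is fixed and constants are ignored. The automorphic representation may be ramified at $p$. If each $a_w$ is $0$ or $N$, then Panchishkin's condition imposes no ordinarity on it.

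\begin{theoremletter}\label{B}
Let $F$ be totally real. Let $\Pi$ be a cohomological cuspidal representation of $\GL_{2n}(\A_F)$ with a Shalika model, unramified and $Q$-ordinary above $p$ in the sense of \cite{DJR}. Let $j+\frac12$ be a critical point, let $a\in\Z$, and let $V$ be the Galois representation with $L(V,s)=L(s+j+\frac12,\Pi\otimes\omega^a)$. Assume that $V$ is absolutely irreducible. Then the corresponding branch $\cL_V\in\Lambda$ of the measure of \cite[Thm.~B]{DJR} satisfies
\[
(\cL_V)=(D_V)\quad\text{in }\Lambda[1/p].
\]
\end{theoremletter}

In both theorems the Selmer group is cotorsion exactly when $\cL_V\neq0$, and a single critical point suffices. By \cite{NT}, Theorem \ref{B} applies to all odd symmetric powers of a non-CM elliptic curve over $\Q$, at every odd prime of good ordinary reduction. In \S\ref{s:var} we deduce the Bloch--Kato conjecture in rank zero, and the existence of non-vanishing twists without the second critical point required in \cite[Thm.~A]{DJR}. We prove nothing about $\mu$-invariants.

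\medskip
The proof starts with a statement in Galois cohomology. We enlarge $\Lambda$ by variables coming from characters ramified at primes congruent to $1$ modulo a growing power of $p$. Theorem \ref{t:rigid} concerns a system of functions of these variables which acquires an Euler factor whenever a prime is added. If its zeros lie, as a set, on the Selmer divisors of certain finite lists of representations, then the system is the determinant of the Selmer complex of $V$. The reason is that a well chosen new prime joins a Selmer divisor to the zero locus of an Euler factor, where multiplicities can be read off.

The set-theoretic statement comes from Eisenstein congruences. Instead of one Klingen family we use the tower of doubling kernels on $\mathrm U(n,n)\times\mathrm U(n+k,n+k)$, $k\geqslant0$. The bottom of the tower is the $p$-adic $L$-function. For large $k$ the kernel does not vanish: its Fourier coefficients can be multiplied by arbitrary theta series, and the ordinary projector kills no ideal which is non-zero on every component (Lemma \ref{l:ideal}). At a zero of the $p$-adic $L$-function, the first non-zero member of the tower is therefore a cusp form, and Ribet's method \cite{Ri} turns it into a Selmer class.

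\medskip
Several ingredients have a history. Eisenstein congruences on unitary groups are developed in \cite{SU,Hs}; see also \cite{Ta,Mu}. The closest result in general signature is Wan's \cite{Wa}, which deduces the non-vanishing of a central value from the finiteness of a Selmer group. Loeffler and Zerbes \cite{LZ} obtain one divisibility for symmetric cubes, Peng \cite{Pe} proves cases of the Bloch--Kato conjecture for self-dual motives, and Radziwi\l\l\ and Yang \cite{RY} find non-vanishing twists for $\GL_4/\Q$. The use of first occurrence imitates Rallis's tower property. Ultraprimes and their cohomology are due to Sweeting \cite{Sw}, following Taylor--Wiles and Scholze. Primes detecting a class and a dual class go back to Kolyvagin and Mazur--Rubin \cite{MR}. Rigidity of Euler systems of positive rank is studied in \cite{SK}, and tame deformations of Selmer groups also occur in \cite{Notes}. We use Mok's classification \cite{Mok}, and hence the results on the stabilized twisted trace formula on which it depends.

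\tableofcontents

\section{\bf Galois cohomology}

\subsection{Ultraprimes}
Fix a non-principal ultrafilter on the positive integers $\nu$. Limits, and assertions about sequences, are taken along it. For Banach spaces $B_\nu$, let $\lim B_\nu$ be the space of bounded sequences modulo null sequences. The field $\mathbf C=\lim\C_p$ is complete and algebraically closed. Let $\mathbf G_F$ be the ultrapower of $G_F$.

Let $F_\nu$ be generated over $F$ by the $p^\nu$-th roots of all $x\in F^\times$ such that $(x)$ is a $p^\nu$-th power. It is unramified outside $p$. If $w$ splits completely in $F_\nu$, class field theory gives a character $\eta_w:G_F\to\Z/p^\nu$ which is totally ramified at $w$ and unramified elsewhere. An \emph{ultraprime} $\gw$ is a sequence of such primes $w_\nu$, split completely over $\Q$, together with such characters. We put $\eta_{\bar w}=\eta_w^c$.

Let $\Sigma$ be a finite set of ultraprimes with distinct residue characteristics, and let $\Sigma_\nu$ consist of the corresponding $w_\nu$ and $\bar w_\nu$. Put
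\[
\Delta_\nu=(\Z/p^\nu)^{\Sigma_\nu},\qquad R_\nu=\cO_{\C_p}[[\Gamma]][\Delta_\nu].
\]
Write again $\Psi$ for the tautological character, and $1+X_w$ for the standard generators of $\Delta_\nu$. Set
\[
\X=\prod_{\gw\in\Sigma}X_wX_{\bar w}\bigl((1+X_w)(1+X_{\bar w})-1\bigr).
\]
Fix a character $b:\Gamma\to\C_p^\times$ and a small radius $\delta$. Let $\B_\Sigma$ be the closed polydisc over $\mathbf C$ of radius $\delta$ around $(b,0)$, in the variables of $\Gamma$ and the $X_w$. The functions $\log\Psi(g)$ give it affine coordinates. A bounded sequence in $R_\nu[1/p]$ has a limit, which is analytic on $\B_\Sigma$. Passage to the limit is multiplicative, since $(1+X)^{p^\nu}\to1$.

Given a finite set $S$ of places, a \emph{limit cochain} on $\mathbf G_F$ is a limit of uniformly bounded continuous cochains on the groups $G_{F,S\cup\{p\}\cup\Sigma_\nu}$. Let $\tau=(\tau_\nu)$ with $\tau_\nu$ trivial on $F_\nu$ and on the Galois closure of $F$. By Chebotarev's theorem there is an ultraprime, disjoint from any given ones, whose Frobenius has the same value as $\tau$ on finitely many given representations and limit cochains. We say that it has Frobenius $\tau$.

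\subsection{Selmer complexes}
A \emph{Selmer datum} $W$ is one of the following.
\begin{itemize}
\item First kind: an absolutely irreducible representation of $G_F$, twisted by $\Psi^{-1}$, with local subrepresentations $W_w^+$ for $w\mid p$ such that $\sum_w[F_w:\Q_p]\dim W_w^+=\sum_{v\mid\infty}\dim W^{G_{F_v}}$.
\item Second kind: a totally even or totally odd character of $G_{F^+}$ which is a power of $\varepsilon$ times a character of finite order, twisted by $(\Psi\Psi^c)^{\pm1}$. Here $W^+=W$ in the even case and $W^+=0$ in the odd case.
\end{itemize}
Take the Selmer complex of a lattice in $W$ over $\Lambda[\Delta_\nu]$, with the conditions $W^+$ at $p$, no condition at $\Sigma_\nu$, and the unramified condition elsewhere. It is perfect, of Euler characteristic zero, and the ranks of its minimal model are bounded in $\nu$. Taking the limit of the differentials gives a perfect complex $C_{W,\Sigma}$ on $\B_\Sigma$. Put $s_W(y)=\dim H^1(C_{W,\Sigma}\otimes y)$. This function is upper semicontinuous, and $s_W(Y)$ denotes its generic value on an irreducible subset $Y$.

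The following properties are limits of the corresponding ones in \cite[Ch.~6--7]{Ne}. The error terms in duality come from the fixed ramified places and are killed by a fixed power of $p$.
\begin{enumerate}
\item[(S1)] Near a point $y$ with $\X(y)\neq0$ and $\Sigma\neq\emptyset$, the complex is given by a square matrix of size $s_W(y)$, vanishing at $y$, in degrees $1$ and $2$. The group $H^1(C_{W,\Sigma}\otimes y)$ maps onto the classes of limit cocycles satisfying the local conditions.
\item[(S2)] At such a point the local complexes at $\Sigma$ are acyclic, and $H^2(C_{W,\Sigma}\otimes y)$ is dual to the analogous $H^1$ for $W^*$.
\item[(S3)] Let $\Sigma'=\Sigma\cup\{\gw\}$. On $\B_\Sigma\times0$ there is a triangle
\[
C_{W,\Sigma}\longrightarrow C_{W,\Sigma'}\longrightarrow\bigoplus\bigl[W\xrightarrow{\Fr-1}W\bigr],
\]
with last term in degrees $1,2$, summed over the one or two new places. The connecting map is the transpose of evaluation of dual classes at Frobenius.
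\end{enumerate}
The determinant $\PP_{W,\gw}$ of the last term is the \emph{Euler factor}. For $W$ of the first kind, let $D_{W,\Sigma}$ be the determinant of $C_{W,\Sigma}$, defined up to a unit, and equal to zero if the complex is not generically acyclic. It is a regular function, because $H^0$ and $H^3$ vanish in codimension one. It restricts to $\PP_{W,\gw}D_{W,\Sigma\smallsetminus\gw}$.

\subsection{Choosing a prime}\label{s:choose}
Let $V\subset V'$ be sums of absolutely irreducible Panchishkin representations of $G_F$, whose duals are Selmer data. Assume that $V'$ is pure, has distinct Hodge--Tate weights, and satisfies $V'^c\simeq V'^*\otimes\vartheta$, with $\vartheta$ a power of $\varepsilon$ times a character of finite order.

Let $\cW$ be a finite set of Selmer data. Those of the first kind are to have the form $\varrho^*(i)\otimes\chi$. Here $\varrho$ is a constituent of $V'$, the local subspaces are the twists of those of $\varrho^*$, and $\chi$ lies in a group of quadratic characters each non-trivial member of which ramifies at a place prime to $p$ where $V'$ does not. We assume that $\cW$ contains $\cW_0=\{\varrho^*:\varrho\subset V\}$, and write $D_\Sigma$ and $\PP_\gw$ for the products over $\cW_0$. Thus $D_\emptyset=D_V$.

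Fix a finite extension $F_0/F$, Galois over $\Q$, which trivializes all these finite order characters. Fix also a quadratic Dirichlet character $\chi_0$ of prime conductor $q$, with $F_0$ and $V'$ unramified above $q$. An ultraprime with Frobenius $\tau$ is \emph{admissible} if $\tau$ is trivial on $F_0$, $\chi_0(\tau)=-1$, and $V(\tau)$ does not have the eigenvalue $1$. Then $\PP_\gw$ is non-zero even when all $X_w$ are set to zero. \emph{From now on all ultraprimes are admissible.}

\begin{lemma}\label{l:reg}
There is $\tau_0\in G_{F_0}$, trivial on every $F_\nu$, such that $V'(\tau_0)$ is close to $1$ and $\log V'(\tau_0)$ has distinct non-zero eigenvalues.
\end{lemma}
\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the image of $V'\oplus\varepsilon$, and let $\mathsf w$ be the weight of $V'$. By \cite{Bo}, $\mathfrak g$ is algebraic. By purity the Zariski closure of a Frobenius element contains the weight cocharacter, so $(\mathsf w,-2)\in\mathfrak g$. Sen's theorem then gives an element of $\ker(d\varepsilon)\otimes\C_p$ with eigenvalues $h+\mathsf w/2$, where $h$ runs over the Hodge--Tate weights at one embedding. These are distinct. They are non-zero, because the weights at the conjugate embedding are the $-\mathsf w-h$ and $a_w+a_{\bar w}=\dim V'$. So a general element of $\ker(d\varepsilon)$ has the required eigenvalues.

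The fields $F_\nu$ cut out a quotient of $\ker(d\varepsilon)$ on which $G_F$ acts by $\varepsilon$. This quotient is zero, since the adjoint representation has weight $0$.
\end{proof}

Call $\Sigma$ \emph{ample} if $\#\Sigma\geqslant3$ and, for all $w\mid p$ and all non-negative integers $(e,e')\neq(0,0)$, the image of $G_{F_w}$ under $\Psi^e(\Psi^c)^{e'}$ has $\Z_p$-rank at least $2$. Then the locus where this local character is prescribed has codimension at least $2$.

Ample sets exist. Inertia at $w$ contributes rank one through the cyclotomic character. If $(x_w)$ is a power of $w$, then $\eta_\gw(\Fr_w)$ is proportional to the Kummer symbol of $x_w$ at $\gw$. The $x_w$ are independent modulo units, so these symbols can be given general values.

Call $\Sigma$ \emph{good} if it is ample and $s_W(\B_\Sigma)=0$ for all $W\in\cW$.

\begin{lemma}\label{l:key}
Let $\Sigma$ be ample. Let $Y$ be either $\B_\Sigma$ or, if $\Sigma$ is good, a prime divisor not contained in $\X=0$. Assume that $Y$ contains a point $y_0$ at which the variables of three ultraprimes vanish. Let $W\in\cW$ satisfy $s=s_W(Y)>0$, and let $Z\subsetneq Y$ be closed. Then there are an ultraprime $\gw$, an affine hyperplane $\cH\neq Y$ and a point $y\in(Y\cap\cH)\smallsetminus Z$ with the following properties.
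\begin{enumerate}
\item[(a)] No $\PP_{W',\gw}$ vanishes identically on $Y$. Near $y$, its divisor is $\cH$ if $W'$ and $W$ are both of the second kind, or are twists of the same $\varrho^*$. Otherwise it is a unit at $y$.
\item[(b)] Near $(y,0)\in\B_{\Sigma\cup\gw}$ there is a function $a$ with $\partial a/\partial X_w\neq0$ which vanishes on $\cH\times0$ and wherever $s_W\geqslant s$.
\item[(c)] If $W$ is of the first kind and $W'\neq W$ is a given twist of the same $\varrho^*$ with $s_{W'}(Y)=1$, one can also arrange that $\partial D_{W',\Sigma\cup\gw}/\partial X_w=0$ at $(y,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $Z$ so that on $Y\smallsetminus Z$ all $s_{W'}$ are constant, $\X\neq0$, and the restrictions of all $W'$ and $W'^*$ to decomposition groups at $p$ have no trivial constituent. The last condition is possible by ampleness. It ensures that Selmer classes inject into global cohomology.

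\emph{The point.} Let $\iota$ be an inertia element at $q$ with $\chi_0(\iota)=-1$. Let $z$ lie in the group generated by inertia at the three ultraprimes, and put $\tau_1=\iota z\tau_0^{p^t}$. As $t\to\infty$, the affine functions $l=\log\Psi(\tau_1)$ and $\bar l=\log\Psi^c(\tau_1)$ tend to linear forms $l_z,\bar l_z$ vanishing at $y_0$.

The Euler factors attached to $\tau_1$ vanish simply along the hyperplanes $l=c$, along $\bar l=-c$ if $F$ is CM, and along $l+\bar l=0$ for the second kind. Here $c$ runs over the eigenvalues of $\log V'^*(\tau_1)$, which are distinct, non-zero, and tend to $0$.

For $z$ outside a proper Zariski closed set, $l_z$, $\bar l_z$ and $l_z+\bar l_z$ are non-constant on $Y$ and on each component of $Z$ of codimension one in $Y$. Indeed, the linear forms which are constant on a set of codimension at most $2$ span a space of dimension at most $2$. If $F$ is CM and $Y$ is a divisor, we may also assume that $Y$ does not contain $\{l_z=\bar l_z=0\}$, since these subspaces cover the whole space as $z$ varies over $\mathbf C$. All these conditions persist for $l,\bar l$ and for the nearby parallel subspaces when $t$ is large.

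Let $\cH$ be one of the hyperplanes $l=c$ or $l+\bar l=0$ belonging to $W$. It meets $Y$ near $y_0$, and a general point $y$ of $Y\cap\cH$ satisfies (a) and avoids $Z$. Since $Y$ and $\cH$ are defined over $\bar\Q_p$, we take $y$ defined over a finite extension $E'$ of $\Q_p$. Some $X_{w'}$ is non-constant on $Y\cap\cH$. So we can also ensure that
\begin{equation}\label{e:trace}
\Tr_{E'/\Q_p}\log(1+X_{w'}(y))\neq0 .
\end{equation}

\emph{The prime.} Let $\mathbf N$ be the ultraproduct of the subgroups of $G_{F_0}$ acting trivially on $V'$, $\Gamma$, $\Delta_\nu$, $\chi_0$ and all the fields $F_\mu$. Modulo $\mathbf N$, inertia at $\Sigma$ provides a central element $\zeta$ which acts on $W_y$ by a scalar different from $1$. Hence a non-zero class restricts to a non-zero equivariant homomorphism on $\mathbf N$, whose image spans $W_y$ by irreducibility. The same holds for $W_y^*$.

By (S2) there are non-zero Selmer classes $\kappa$ for $W_y$ and $\kappa^*$ for $W_y^*$. The coinvariants of $\tau_1$ on $W_y$ and on $W_y^*$ are lines, and the images of $\kappa(\tau_1h)$ and $\kappa^*(\tau_1h)$ in them are non-constant affine functions of $h\in\mathbf N$. Choose $h$ so that both are non-zero, and let $\gw$ have Frobenius $\tau=\tau_1h$.

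\emph{Proof of} (b). By (S3), the group $H^1$ at $(y,0)$ is the same as at $y$. So the new complex is locally an $s\times s$ matrix $\mathsf A$ vanishing at $(y,0)$.

In the limit, Frobenius and tame inertia at $w$ commute. The local complex at $w$ is therefore the Koszul complex on $(X,P)$, where $X$ is the eigenvalue of inertia minus $1$, and $P$ is the relevant simple eigenvalue of Frobenius minus $1$. We choose the lift of Frobenius so that $P$ does not involve $X_w$. Localization at $w$ is a map of complexes. It yields row vectors $u,v_1,v_2$ with
\[
u\mathsf A=Xv_1+Pv_2,
\]
where $v_1(y,0)$ is evaluation of cocycles at $\tau$. Hence the $X_w$-derivative of $u\mathsf A$ at $(y,0)$ is a non-zero multiple of this evaluation. Take for $a$ an entry of $u\mathsf A$ with non-zero derivative.

\emph{Proof of} (c). Let $\kappa'$ generate the Selmer group of $W'_y$. As $\Q_p$-representations, $W'_y$ and $W_y^*$ have no common constituent, by \eqref{e:trace}. Neither do $W'_y$ and $W_y$: the norm of the determinant detects $i$, and ramification detects $\chi$. So the image of $\mathbf N$ under $(\kappa,\kappa^*,\kappa')$ has finite index in the product of its images under $(\kappa,\kappa^*)$ and under $\kappa'$.

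In the coinvariants, $\kappa'([\zeta,\tau_1])=(\zeta-1)\kappa'(\tau_1)$. Hence $\kappa'(\tau_1)$ lies in the image of $\Q_p\kappa'(\mathbf N)$. Replace $\tau_1$ by a $p$-power, which does not change the hyperplanes. We can then choose $h$ as before and with $\kappa'(\tau)=0$ in the coinvariants.

If $s_{W'}(y,0)=2$, the determinant vanishes to order $2$. Otherwise the matrix $\mathsf A'$ for $W'$ has size one. Then $u$ is a unit, because $H^2$ surjects onto the local $H^2$ by (S3), and the computation above gives $\partial\mathsf A'/\partial X_w=0$.
\end{proof}

\begin{corollary}\label{c:good}
Every $\Sigma$ is contained in a good set.
\end{corollary}
\begin{proof}
Make $\Sigma$ ample and apply the lemma with $Y=\B_\Sigma$. By (b) the generic value of $s_W$ drops. By (a) none of the others grows.
\end{proof}

\subsection{Rigidity}

\begin{theorem}\label{t:rigid}
Let $\cL_\Sigma$ be analytic functions on the polydiscs $\B_\Sigma$. Let $\cW_1,\cW_2\subset\cW$ be subsets whose common members of the first kind lie in $\cW_0$. Assume:
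\begin{enumerate}
\item[(R1)] $\cL_{\Sigma\cup\gw}$ restricts to a unit times $\PP_\gw\cL_\Sigma$;
\item[(R2)] for $\Sigma$ ample, outside $\X=0$ and a subset of codimension $2$, every zero $y$ of $\cL_\Sigma$ satisfies $s_{W_1}(y)s_{W_2}(y)\neq0$ for some $W_1\in\cW_1$ and $W_2\in\cW_2$.
\end{enumerate}
Then $\cL_\emptyset$ and $D_V$ generate the same ideal in the local ring at $b$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $\Sigma$ be good, so that $\cL_\Sigma\neq0$ by (R2). Let $Y\not\subset\{\X=0\}$ be a component of the divisor of $\cL_\Sigma$. Suppose that $\ord_YD_{W,\Sigma}\leqslant1$ for all $W$ of the first kind and $s_W(Y)=0$ for all $W$ of the second kind. We claim that $D_\Sigma$ vanishes on $Y$.

Take a counterexample $(\Sigma,Y)$ for which $\cW(Y)=\{W:s_W(Y)>0\}$ is minimal. Add an ultraprime whose Euler factors do not vanish on $Y$. By (R1) some component $Y'$ of the new divisor contains $Y\times0$. It is again a counterexample, and $\cW(Y')\subset\cW(Y)$. So we may assume that $Y$ has a point $y_0$ as in Lemma \ref{l:key}.

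By (R2), $\cW(Y)$ contains two distinct data $W,W'$. Apply the lemma to $W$, with $Z$ containing the singular locus of $Y$ and its intersections with the other components of the divisors of all $D_{W'',\Sigma}$. Include (c) if $W'$ is a twist of the same $\varrho^*$. By minimality $\cW(Y')=\cW(Y)$. So $Y'$ is defined by $a$ near $(y,0)$, and it contains $\cH\times0$.

Since $D_{W',\Sigma\cup\gw}$ vanishes on $Y'$, the Euler factor of $W'$ vanishes on $\cH$, and we are in case (c). Near $y$, the restriction of $D_{W',\Sigma\cup\gw}$ has divisor $Y+\cH$, and the restriction of $a$ vanishes on both components. So $D_{W',\Sigma\cup\gw}/a$ is a unit. This contradicts (c).

\emph{Step 2.} From now on $\Sigma$ is good and contains two disjoint good subsets. By (R1) and (S3), neither $\cL_\Sigma$ nor $D_\Sigma$ vanishes identically when the variables of one ultraprime are set to zero. In particular both are prime to $\X$. We show that
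\[
\ord_Y\cL_\Sigma=\ord_YD_\Sigma
\]
for every prime divisor $Y$ through $(b,0)$, by induction on $\sum_Ws_W(Y)$, for all such $\Sigma$ at once. We may assume $Y\not\subset\{\X=0\}$. If the sum is zero, both orders vanish by (R2).

Otherwise choose $W$ with $s_W(Y)>0$ and apply Lemma \ref{l:key}. Take $y$ on no other component of the divisor of $\cL_\Sigma$ or of the loci $s_{W'}>0$. Put $\Sigma'=\Sigma\cup\gw$, and let $Y'\supset Y\times0$ be a prime divisor. By (a), $s_{W'}(Y')\leqslant s_{W'}(Y)$ for all $W'$. If the inequality is strict for $W$, the induction hypothesis applies to $Y'$. If not, then $Y'\supset\cH\times0$ by (b), and there are two cases.

If $\PP_\gw$ is a unit at $y$, then neither $\cL_{\Sigma'}$ nor $D_{\Sigma'}$ vanishes on $\cH\times0$, so both have order $0$ along $Y'$. Otherwise both restrict to functions with a simple zero along $\cH$. Each then has exactly one component through $\cH\times0$, of multiplicity one. The component of $\cL_{\Sigma'}$ satisfies the hypotheses of Step 1, by (a). So the two components coincide, and again the orders along $Y'$ agree.

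Thus $\cL_{\Sigma'}/D_{\Sigma'}$ is a unit at the generic point of $Y\times0$. Restricting it proves the equality for $Y$.

\emph{Step 3.} By Step 2, $\cL_\Sigma/D_\Sigma$ is a unit at $(b,0)$. Set all $X_w=0$ and cancel the Euler factors, which are non-zero.
\end{proof}

\section{\bf Measures attached to Eisenstein series}

\subsection{$p$-adic modular forms}
Let $K$ be a CM field in which $p$ is unramified, with all places above $p$ split in $K/K^+$. Let $G_m=\mathrm U(m,m)$ be the quasi-split unitary group over $K^+$, with Siegel parabolic $HU$, where $H=\GL_m(K)$. We use hyperspecial subgroups adapted to the standard additive character $\mathbf e$. Let $H^s\subset\GL_m(\cO_{K,p})$ be the principal congruence subgroup of level $p^s$.

The Fourier coefficients of a holomorphic form of scalar weight and arbitrary level give a bounded function $\cF(\beta,a,g)$. Here $\beta\geqslant0$ is hermitian, $a\in\GL_m(K_p)$ and $g\in G_m(\A^p_f)$. We multiply by the value of the weight at $a$, so that
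\[
\cF(\beta,\gamma a,\gamma g)=\cF(\gamma^*\beta\gamma,a,g)\qquad(\gamma\in\GL_m(K)).
\]
Let $\cV_m$ be the union, over tame levels, of the closures of the $\C_p$-spans of these functions for the supremum norm. It is a ring, and $\GL_m(K_p)\times G_m(\A_f^p)$ acts on it by isometries. It is stable under multiplication of coefficients by $\Phi(a^*\beta a)$ for continuous compactly supported $\Phi$, because for locally constant $\Phi$ this is a combination of translations by $U$. Restriction maps $\cV_{n+m}$ to $\cV_n\hat\otimes\cV_m$.

Let $\cV_m^+$ be the subspace supported where $a^*\beta a$ is integral. For $z\in K_p^\times$ with $z\bar z$ integral, let $U_z$ be translation by $z$ followed by truncation to this support. A form is \emph{cuspidal} if its singular coefficients vanish.

The space $\cV_m^+$ is the space of functions on the Igusa tower. We use the following standard facts at a neat tame level; see \cite[Ch.~8]{Hi}, \cite{Lan}, \cite[\S\S5--6]{SU} and \cite{EHLS}. They are stated there for similitude groups, and our spaces come from unions of connected components. Let $A_s$ be the ring of $H^s$-invariants in the reduction of the unit ball of $\cV_m^+$, for $s\geqslant1$, and let $\ga_s$ be its cuspidal ideal.
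\begin{enumerate}
\item[(I1)] $A_s$ is the coordinate ring of the minimally compactified Igusa variety over $\bar{\mathbb F}_p$. The ideal $\ga_s$ defines the boundary, which meets every component. The complement of the boundary is smooth, and $H^0/H^s$ acts freely on it.
\item[(I2)] Multiplication of coefficients by the coordinates of $a^*\beta a$ defines derivations of $A_s$. By Kodaira--Spencer they generate the tangent sheaf away from the boundary.
\item[(I3)] Let $\cF\in\cV_m^+$ have norm at most $1$, and be cuspidal and $H^s$-invariant up to errors of size $c<1$. Then $\cF$ is within $c$ of a holomorphic cusp form of the same tame level, fixed by $H^sU(\cO_{K^+,p})$, of parallel scalar weight $2r$. Here $r$ is any large multiple of an integer $r_0(c)$, and $r_0(c)=r_0$ is constant for $c\geqslant1/p$.
\end{enumerate}
For (I3), one lifts $\cF$ to a cuspidal function on the multiplicative ordinary locus at level $p^s$. This locus is open and closed in the affinoid where a lift of a power of the Hasse invariant has absolute value one, and one clears denominators.

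\begin{lemma}\label{l:ideal}
\emph{(i)} The projector $e=\lim U_p^{j!}$ exists on $A_s$ and has finite rank.

\emph{(ii)} Let $s\geqslant s_0\geqslant1$, and let $\ell\neq0$ be a functional on $\ga_{s_0}$ with $\ell e=\ell$. Let $\cF_i\in A_s$ be functions which do not all vanish identically on any component. Then $\ell(\Tr(\cF_ih))\neq0$ for some $i$ and some $h\in\ga_s$, where $\Tr$ is the trace for $H^{s_0}/H^s$.
\end{lemma}

\begin{proof}
Let $\cF\in A_s$, let $r$ be sufficiently divisible, and put $\mathsf q=p^{2r}$. At a fixed finite set of representatives of the cusps, $U_p^r$ replaces the coefficient at $\beta$ by that at $\mathsf q\beta$. Hence
\begin{equation}\label{e:frob}
U_p^r(\cF^{\mathsf q}\cF')=\cF\,U_p^r(\cF').
\end{equation}
Filter $A_s$ by degree in a finite set of generators satisfying \eqref{e:frob}. Then $U_p^r$ maps degree $t$ into degree $t/\mathsf q+O(1)$, which proves (i). It also follows that $e(\cF^{\mathsf q})=e(\cF)$ for $r$ sufficiently divisible.

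Let $I$ be the ideal of those $\cF\in\ga_s$ with $\ell(\Tr(\cF A_s))=0$. It is radical: if $\cF^j\in I$, then $\ell\Tr(\cF h)=\ell\Tr(\cF^{\mathsf q}h^{\mathsf q})=0$. It is stable under the derivations of (I2), by the Leibniz rule, since $U_p$ kills their images. Away from the boundary, its zero set is therefore a union of components.

If (ii) fails, then $\cF_i\ga_s\subset I$ for all $i$, so $I=\ga_s$ and $\ell$ kills $\Tr(\ga_s)$. By (I1) the ideal $J=\Tr(A_s)$ has its zeros in the boundary. For $\cF\in\ga_{s_0}$ a high power $\cF^{\mathsf q}$ thus lies in $J\ga_{s_0}\subset\Tr(\ga_s)$. Then $\ell(\cF)=\ell(\cF^{\mathsf q})=0$, a contradiction.
\end{proof}

Let $\mathsf V$ be an algebraic representation of $H$. Since $H^{s_0}$ acts trivially on a lattice modulo $p$, part (i) shows that $e$ exists and has finite rank on the cuspidal forms in $(\cV_m^+\otimes\mathsf V)^{H^{s_0}}$ of each tame level.

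\subsection{The Siegel Eisenstein measure}\label{s:eis}
Let $K\supset F$, with the ultraprimes split completely in $K$. Let $\psi$ be an algebraic Hecke character of $K$ satisfying the condition on inertia in Theorem \ref{A}(1). Put $\Xi=(\psi\Psi)^c$, a character of $K$ with values in $R_\nu^\times$.

Let $S$ be a finite set of places of $K^+$, prime to $p$, containing the other places where $K$ or $\psi$ ramifies. We are in the \emph{split situation} if all places of $S$ split in $K$, and the primes above them generate the class group. We write $v\in\Sigma_\nu$ for the places of $K^+$ corresponding to $\Sigma_\nu$.

Fix $n$ and let $M=2n+k$ with $k\geqslant0$. A \emph{section} at $v\nmid p$ is a smooth function on $G_M(K_v^+)$ satisfying $f(aug)=(\Xi|\cdot|^n)(\det a)f(g)$. Its Whittaker integral at a non-singular $\beta$ is
\[
W_\beta(f)(g)=\int f(wu(x)g)\,\mathbf e(-\tr\beta x)\,dx.
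\]
We permit the following sections.
\begin{itemize}
\item For $v\notin S\cup\Sigma_\nu$, the spherical section $f_v^\circ$ whose value at $1$ is
\[
d_{M,v}=\prod_{i=0}^{M-1}L_v(2n-i,\Xi|_{K^+}\epsilon_{K/K^+}^i).
\]
\item For $v\in\Sigma_\nu$, any $R_\nu$-valued section.
\item For $v\in S$, a good section in the sense of \cite{Ya}, independent of $\nu$. It is a rational function of the unramified parameter. In the split situation we use only the Godement sections \eqref{e:god}.
\end{itemize}
The Whittaker integrals are $R_\nu$-valued in the first two cases, since the volumes involved are prime to $p$. In the third they are Laurent polynomials in the parameter, with bounded coefficients. For non-singular $\beta>0$ define
\begin{equation}\label{e:eis}
\cE(f,\Phi)(\beta,a,g)=(\Xi_p\varepsilon_p^n)(\det a)\cdot(\Xi_p|_{K^+}\varepsilon_{K^+,p}^{-k})(\det\beta)\cdot\Phi(a^*\beta a)\prod_{v\nmid p}W_\beta(f_v)(g_v).
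\end{equation}

\begin{prop}\label{p:eis}
\emph{(i)} If $\Phi$ is supported on invertible matrices, then \eqref{e:eis} defines an element of $\cV_M\hat\otimes R_\nu$. Its norm is bounded in terms of $|\Phi|$ and the sections at $S$ only.

\emph{(ii)} In the split situation with $\Sigma\neq\emptyset$, and for any $\Phi$, one can add singular terms to $\X^{2M}\cE(f,\Phi)$ so as to obtain an element of $\cV_M\hat\otimes R_\nu$, bounded in $\nu$ and equivariant in $f$. Its coefficients at $\diag(\beta',0)$, restricted to $G_{M-1}$, are a bounded multiple of those of the same series in rank $M-1$, formed with the restrictions of $\Phi$ and $f$. For $v\notin\Sigma_\nu$, the restriction of $f_v$ is divided by $d_{M,v}/d_{M-1,v}$.
\end{prop}

\begin{proof}
A bounded power series with values in a Banach space lies in a closed subspace if its values on a Zariski dense set do. We use the characters whose restriction to $K^+$ is a power of $\varepsilon$ times a finite order character unramified at $p$. Such a character is an algebraic character $\Xi_0$ unramified at $p$, times $x\mapsto\xi(x/\bar x)$ for a $p$-adic character $\xi$ of $\mathrm U(1)$. Twisting by $\xi$ multiplies the series by $\xi\circ\det\in\cV_M$. So we may assume $\Xi=\Xi_0$, and we approximate it by $\Xi_0\varepsilon^r$, where $r\to\infty$ and $r\to0$ in $\Z_p\times\Z/(p-1)$.

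For these characters the holomorphic Eisenstein series converges. Let $\kappa$ be its weight. Divide it by its archimedean constant, which is $\prod_i\bigl((2\pi i)^{\kappa-i}/\Gamma(\kappa-i)\bigr)^{[K^+:\Q]}$ up to a unit. Its non-singular coefficients are then $\mathrm N(\det\beta)^{\kappa-M}\prod_{v<\infty}W_\beta(f_v)$; see \cite[\S\S18--19]{Sh1}.

For (i), take $\Phi$ locally constant and use at $p$ the section supported on the big cell with the appropriate Fourier transform. This gives \eqref{e:eis}, with no singular terms.

For (ii), use $f^\circ_v$ at $p$. At a split place, $W_\beta(f^\circ_v)(1)$ is the sum, over lattices $L$ with $\beta\cO^M\subset L\subset\cO^M$, of the value of $\Xi|_{K^+}|\cdot|^{-k}$ at the index ideal of $L$. After multiplication by $\mathrm N(\det\beta)^{\kappa-M}$, only $L=\beta\cO^M$ survives in the limit. This gives \eqref{e:eis} with $\Phi$ the characteristic function of the integral matrices. A general $\Phi$ follows by translating and twisting.

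By the constant term formula, the singular coefficients are those of the series in rank $M-1$, multiplied by $L^{\Sigma_\nu}(1-k,\Xi|_{K^+}\epsilon_{K/K^+}^{M-1})$ and its gamma factor. The restricted sections are permitted, by \S\ref{s:god}. At characters where $\X\neq0$, the functional equation turns this factor into a value at a negative integer times Gauss sums. The Gauss sums are interpolated by a unit of $R_\nu$. By \cite{DR}, the limit of the $L$-value is a pseudo-measure, and $\X$ clears its denominator. So $\X^2$ times the factor is bounded, and (ii) follows by induction on $M$.
\end{proof}

\subsection{The tower of kernels}
Put $m=n+k$, and write $\beta=\left(\begin{smallmatrix}\beta_1&B\\B^*&\beta_2\end{smallmatrix}\right)$ with diagonal blocks of sizes $n$ and $m$. Let $P$ be a continuous compactly supported function on the matrices $B\in\mathrm M_{n\times m}(K_p)$ of rank $n$. Take $\Phi=\mathbf 1(\beta_1)P(B)\mathbf 1(\beta_2)$, where $\mathbf 1$ is the characteristic function of the integral matrices. Define
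\[
\cK_k(f,P)=\cE(f,\Phi)|_{G_n\times G_m}.
\]
This kernel is cuspidal in the first variable, since $\beta\geqslant0$ and $\operatorname{rk}B=n$ force $\beta_1>0$. The group $H^0$ of the first variable acts through $P\mapsto(\Xi_p\varepsilon_p^n)(\det a)P(a^*\,\cdot)$. The operator $U_z$ in the second variable and $U_{\bar z}$ in the first both replace $P(B)$ by $P(zB)$. Therefore
\begin{equation}\label{e:U}
U_z^{(2)}\cK_k=\Xi_p(z)^m\,\Xi_p(\bar z)^{-n}\,\varepsilon_p(z)^{nk}\cdot U_{\bar z}^{(1)}\cK_k .
\end{equation}

\section{\bf Local considerations}

In this section $v=w\bar w$ is a split place prime to $p$, and $G_m=\GL_{2m}$. Sections belong to the normalized induction $\alpha\circ\det_M\times\alpha'\circ\det_M$, where
\[
\alpha=\Xi_w|\cdot|^{-k/2},\qquad\alpha'=\Xi_{\bar w}^{-1}|\cdot|^{k/2}.
\]
We write $\alpha[k]$ for the segment, or the parameter, of $\alpha\circ\det_k$.

\subsection{Godement sections}\label{s:god}
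For $\phi\in\cS(\mathrm M_{M\times2M})$ put
\begin{equation}\label{e:god}
f_\phi(g)=(\Xi_w|\cdot|^n)(\det g)\int_{\GL_M}\phi((0,h)g)\,(\Xi_w\Xi_{\bar w}|\cdot|^{2n})(\det h)\,d^\times h .
\end{equation}
At a given character, every section arises in this way from some $\phi$ supported in rank $M$. The characteristic function of the integral matrices gives $f^\circ$. A partial Fourier transform expresses $W_\beta(f_\phi)$ as an integral over a compact set of $h$. So it is a Laurent polynomial, and at every character it factors through the twisted $\GL_M$-coinvariants $\mathcal G$ of $\cS(\mathrm M_{M\times2M})$.

By the Iwasawa decomposition of $h$ for the parabolic of type $(M-1,1)$, the restriction of $f_\phi$ to $G_{M-1}$ is a sum of Godement sections times Tate integrals. The $L$-factor of these integrals is $d_{M,v}/d_{M-1,v}$.

We use the theta correspondence for general linear groups. By \cite{Mi}, the big theta lift of an irreducible $\sigma$ from $\GL_a$ to $\GL_{a+k}$ has finite length and a unique irreducible quotient, whose parameter is $\sigma^\vee\oplus1[k]$.

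\begin{prop}\label{p:local}
Let $\sigma$ be an irreducible tempered representation of $G_n$. Assume either that one of $\alpha[k],\alpha'[k]$ is juxtaposed to no segment of $\sigma$, or that $\alpha\alpha'$ is unitary. If $\sigma\boxtimes\sigma'$ is a quotient of $\mathcal G$, then $\sigma'$ has finite length, and its irreducible quotients have parameter
\begin{equation}\label{e:param}
(\sigma^\vee\otimes\alpha\alpha')\oplus\alpha[k]\oplus\alpha'[k].
\end{equation}
\end{prop}

\begin{proof}
The Fourier transform interchanges $\alpha$ and $\alpha'$. Suppose first that $\alpha[k]$ is juxtaposed to no segment of $\sigma$. Write $\cS(\mathrm M_{M\times2M})=\cS(\mathrm M_{M\times2n})\otimes\cS(\mathrm M_{M\times2m})$, and filter the first factor by rank.

As a representation of $G_n$, the stratum of corank $i>0$ is induced from the character $\alpha|\cdot|^{(k+i)/2}$ on a first block $\GL_i$. If the generic representation $\sigma$ were a quotient, then $i=1$ and a segment of $\sigma$ would begin at $\alpha|\cdot|^{(k+1)/2}$. This is excluded. So the big theta lift of $\sigma\alpha^{-1}$ to $\GL_M$ is a quotient of $\sigma^\vee\alpha\times1_k$, which is irreducible by \cite{BLM}. Consequently $\sigma'\alpha^{-1}$ is a quotient of the big theta lift of the irreducible representation $(\sigma\alpha^{-1}\times1_k)\otimes\alpha/\alpha'$. This gives \eqref{e:param}.

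In the remaining case both segments are juxtaposed to segments of $\sigma$, and their real exponents are opposite. By symmetry the exponent of $\alpha$ is at least $(k+1)/2$. The strata of rank less than $M$ then do not contribute to $\mathcal G$, which is the induced representation.

Filter it by the orbits of $G_n\times G_m$, as in \cite{HKS}. On $G_n$, a non-open orbit gives a representation induced from $\alpha|\cdot|^{(k+i)/2}$ on a first block, or from $\alpha'|\cdot|^{-(k+i)/2}$ on a last block. By Casselman's criterion it has no tempered quotient. The open orbit shows that $\sigma'$ is a quotient of $\alpha\circ\det_k\times\sigma^\vee\alpha\alpha'\times\alpha'\circ\det_k$. This is a quotient of the standard module with parameter \eqref{e:param}.
\end{proof}

On spherical vectors, the same two theta lifts give an identity of Hecke operators. The spherical Hecke algebra of $G_m$ acts on $f^\circ$ through that of $G_n$, by the map of Satake parameters \eqref{e:param}.

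\subsection{Sections at auxiliary primes}
For $k=0$ the open orbit of $G_n\times G_n$ is a copy of $G_n$. Let $f^\flat$ be the section supported there which is the characteristic function of $G_n(\cO)$. Its doubling zeta integral on a spherical vector is $1$.

\begin{lemma}\label{l:flat}
Let $v\in\Sigma_\nu$ and $k=0$.

\emph{(i)} If $f$ is $R_\nu$-valued and fixed by $G_n(\cO)\times1$, then $\X f$ is an $R_\nu$-linear combination of translates of $f^\flat$ by $1\times G_n$.

\emph{(ii)} If $\Xi$ is specialized to a character unramified at $v$, then $W_\beta(f^\flat)=W_\beta(\PP_vf^\circ)$. Here $\PP_v$ is the Hecke operator in the first variable whose eigenvalue on $\sigma$ is $L(\frac12,\sigma\times\Xi^c)^{-1}$.
\end{lemma}
\begin{proof}
A point outside the open orbit is a subspace which either meets the space of the first $G_n$, or fails to project onto it. Its stabilizer in $G_n(\cO)$ contains an element acting on the fibre by $(1+X_w)^{\pm1}$ or $(1+X_{\bar w})^{\pm1}$. So $\X f$ vanishes there, which gives (i).

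By \cite{PSR}, the Satake transform of $f^\circ$ on the open orbit is the $L$-factor. Hence $\PP_vf^\circ=f^\flat$ for general characters, and (ii) follows by continuity.
\end{proof}

\subsection{Fourier--Jacobi coefficients}
Let $k$ be even, and let $\Omega$ be the Weil representation of $G_{2n}$ on $\cS(\mathrm M_{k\times2n}(K_v))$ attached to the hermitian form $1_k$.

\begin{lemma}\label{l:FJ}
Let $f'$ be a section on $G_{2n}$ for $\Xi|\cdot|^{-k/2}$, and let $\phi\in\Omega$. There is a section $f$ on $G_M$ such that, for $\beta'$ non-singular and $g\in G_{2n}$,
\[
W_\beta(f)(g)=W_{\beta'}(f')(g)\cdot\Omega(g)\phi(x),\qquad
\beta=\begin{pmatrix}\beta'+x^*x&x^*\\x&1_k\end{pmatrix}.
\]
If $\phi$ is the characteristic function of the integral matrices, then $f$ can be taken integral when $f'$ is, and $f'\mapsto f$ commutes with $G_{2n}(\cO)$. For this $\phi$ the identity also holds for the two sections $f^\circ$, at every unramified place.
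\end{lemma}
\begin{proof}
Let $\mathcal N$ be the unipotent radical of the parabolic with Levi subgroup $\GL_k(K_v)\times G_{2n}$, and let $w_k$ be the Weyl element in the last $k$ coordinates. Consider the sections supported on the open orbit $w_k\mathcal NG_{2n}$. Integrate them over the centre of $\mathcal N$ against the character attached to $1_k$. By the Stone--von Neumann theorem this maps them onto the tensor product of $\Omega$ with the induced representation of $G_{2n}$. The remaining integrations in $W_\beta$ evaluate the first factor at $x$ and apply $W_{\beta'}$ to the second.

For the integral $\phi$, take $f(w_khg)=f'(g)$ for $h\in\mathcal N(\cO)$ and $g\in G_{2n}(\cO)$, and extend by zero outside the corresponding cosets. The last assertion is the reduction formula for Siegel series of a matrix with a unimodular summand.
\end{proof}

\subsection{A tame Shalika integral}
Let $\mathscr W$ be the normalized spherical Shalika function of an unramified representation $\sigma$ of $\GL_{2n}(F_w)$ whose Satake parameters are $p$-adic units. Assume that $\mathbf e$ is unramified. Let $\mathsf q$ be the cardinality of the residue field, and put
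\[
Z(\chi)=\#\GL_n(\mathbb F_{\mathsf q})\int_{\GL_n}\mathscr W\left(\begin{pmatrix}h&\\&1\end{pmatrix}\begin{pmatrix}1&\varpi^{-1}\\&1\end{pmatrix}\right)\chi(\det h)\,dh .
\]

\begin{lemma}\label{l:shalika}
If $\chi$ has conductor $\varpi$ and Gauss sum $g(\chi)$, then $Z(\chi)=\mathsf q^{n(n-1)/2}g(\chi)^n$. If $\chi$ is unramified, then
\[
Z(\chi)/L(\tfrac12,\sigma\otimes\chi)=(-1)^n\mathsf q^{n(n-1)/2}L(\tfrac12,\sigma\otimes\chi)^{-1}+(\mathsf q-1)R(\chi(\varpi)),
\]
where $R$ is a polynomial whose coefficients stay bounded as $\mathsf q\to1$ in $\Z_p$.
\end{lemma}
\begin{proof}
The integrand is supported on integral $h$. Averaging over $\GL_n(\cO)$ introduces the weight $\sum_{x\in\GL_n(\mathbb F_{\mathsf q})}\chi(\det x)\mathbf e(\tr(xh)/\varpi)$. For invertible $\bar h$ this is the usual Gauss sum of $\GL_n$. For singular $\bar h$ it vanishes if $\chi$ is ramified, and it is an integer divisible by $\mathsf q-1$ otherwise. So it remains to bound the integral weighted by an integer-valued function of the rank of $\bar h$.

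This integral is a weighted sum of $\mathscr W(L)(\chi(\varpi)\mathsf q^{-n})^{\operatorname{length}(\cO^{2n}/L)}$ over the lattices $L\subset\cO^{2n}$ which project onto the last $n$ coordinates. Both this condition and the weight depend only on $L+\varpi\cO^{2n}$. By M\"obius inversion it is an integral combination of complete sums over $L\subset L_0$, with $\varpi\cO^{2n}\subset L_0\subset\cO^{2n}$. By Tamagawa's identity, such a sum is a monomial times $\mathscr W(L_0)L(\frac12,\sigma\otimes\chi)$.

Each $\mathscr W(L_0)$ is zero or a unit times some $c_i=\mathscr W(\diag(\varpi1_i,1_{2n-i}))$, $i\leqslant n$. The $i$-th minuscule Hecke eigenvalue equals $\mathsf q^{ni}\binom ni_{\mathsf q}c_i$ plus an integral combination of the $c_{i'}$ with $i'<i$. Since $\binom ni_{\mathsf q}\to\binom ni$, the $c_i$ are bounded.
\end{proof}

\section{\bf $L$-functions and Selmer groups}

\subsection{Automorphic representations}\label{s:aut}
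We use the following consequences of \cite{Mok} and of local-global compatibility \cite{Ca}. Let $\pi$ be a cuspidal representation of $G_m$ which is a holomorphic discrete series at infinity. It has a semisimple de Rham Galois representation $\rho_\pi$, with $\rho_\pi^c\simeq\rho_\pi^*$. This is unramified away from $p$ where $\pi$ and $K$ are, and it corresponds to $\pi_v|\cdot|^{1/2}$ at every split place. Its Frobenius weights lie in $[-2m,2m]$. In scalar weight $2r$ its Hodge--Tate weights are $r+1-i$ and $i-r$, for $1\leqslant i\leqslant m$.

Suppose that the $U_z$ have unit eigenvalues $\lambda(z)$ on a vector of $\pi$. Then the Newton and Hodge polygons meet in the middle. By weak admissibility, for each $w\mid p$ there is a subrepresentation $\Fil_w$ carrying the $m$ largest weights, with
\begin{equation}\label{e:fil}
\det\Fil_w=\lambda|_{K_w^\times}\cdot\varepsilon^{-m(m-1)/2}.
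\end{equation}
The two halves of the cuspidal support of $\pi_v$ have different slopes. So the ordinary part $\pi_v^{\ord}$ of the Jacquet module is irreducible, and the $U_z$ act semisimply on it. Conversely, if $\pi_v$ is generic, the existence of $\Fil_w$ gives such a vector.

Call a representation $V$ of $G_K$ \emph{balanced} if it has dimension $2n$ and distinct Hodge--Tate weights, if all $a_w$ equal $n$, and if it is a sum of representations attached to regular algebraic cusp forms which satisfy (1) and (2) of Theorem \ref{A} with the same $\psi$. Call it \emph{realized} if $V=\rho_\pi\otimes\psi$ for some $\pi$ on $G_n$ as above.

\begin{lemma}\label{l:aux}
\emph{(i)} Let $V$ satisfy (1) and (2) of Theorem \ref{A}. There are characters $\chi_i$, with arbitrarily large weights, such that $V\oplus\bigoplus\chi_i$ is balanced. If (3) holds, it can be taken to be realized.

\emph{(ii)} Let $V$ be balanced over $F$, or as in Theorem \ref{B}. There is a CM field $K\supset F$, multiquadratic over $F^+$ and split above $p$, over which $V$ is balanced and realized by a $\pi$ unramified outside $S\cup\{p\}$, in the split situation. Every quadratic subextension of $K/F$ can be made to ramify outside any given finite set.
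\end{lemma}

\begin{proof}
(i) Take $N$ algebraic characters with $\chi_i\chi_i^c=\varepsilon\psi\psi^c$, of which $N-a_w$ have large positive weights at $w$ and the others large negative weights \cite[Lem.~A.2.5]{BLGGT}. Twist them so that the $\chi_i\psi^{-1}$ are distinct and highly ramified at one inert place $v_0$.

In the multiplicity formula take the holomorphic members at infinity, and the generic members at finite places other than $v_0$. The member at $v_0$ can be chosen to correct the sign attached to each $\chi_i$, and also the sign attached to $V$ if $N$ is odd. The character of a holomorphic discrete series takes the value $(-1)^{i-1}$ on the $i$-th weight for $i\leqslant n$, and $(-1)^i$ for $i>n$, up to a common sign \cite{GGP}. For even $N$, the sign attached to $V$ is therefore the product of the $(-1)^{a_w-N/2}$ over the real places. It is $1$ by (3).

(ii) If $F$ is totally real, first pass to a CM quadratic extension split above $p$. There the polarization of $V$ takes the form $\psi\psi^c$, by \emph{loc.\ cit.} Next make a totally real quadratic extension which splits all non-split places where the field, $V$ or $\psi$ ramifies. Then make a second one, ramified only at split places. Take both to be split above $p$ and ramified at new primes, so that the constituents of $V$ stay irreducible and cuspidal.

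After the second extension, the real places and the inert places come in pairs with identical local data. Hence the holomorphic and the unramified members satisfy the multiplicity formula.
\end{proof}

\subsection{The bottom of the tower}
Until \S\ref{s:tame}, $V=\rho_\pi\otimes\psi$ is balanced and realized over $K$, and $\pi$ is unramified outside $S\cup\{p\}$. Choose $s_0$ so that $\pi$ has an ordinary vector fixed by $H^{s_0}$, and let $\mathsf V$ be the coefficient module of its weight.

Let $\cM$ be the generalized eigenspace of this vector in the cuspidal part of $(\cV_n^+\otimes\mathsf V)^{H^{s_0}}$, for the $U_z$ and the Hecke operators outside $S\cup\{p\}$, allowing any level at $S$. It is admissible, by Lemma \ref{l:ideal}. Let $e_\pi$ be the projection onto it, and let $\cM^{\rm cl}\subset\cM$ be the classical subspace. From now on $P$ is $\mathsf V$-valued and $H^{s_0}$-invariant, so that $e_\pi$ can be applied to the first variable of $\cK_k$.

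\begin{prop}\label{p:double}
Let $k=0$, let $f_v=f^\flat$ for $v\in\Sigma_\nu$, and let $P$ be supported on the orbit of $B=1$, with a fixed value there. For $\chi$ of finite order on $\Gamma\times\Delta_\nu$ and sufficiently ramified above $p$,
\[
e_\pi\cK_0(f,P)(\chi)=u(\chi)\cdot\sL^{\Sigma_\nu}(V\otimes\chi)\cdot z(\chi).
\]
Here $\sL^{\Sigma_\nu}$ omits the Euler factors at $\Sigma_\nu$, and $u$ is a unit of $R_\nu$ times $\chi^c\circ\det$ in the second variable. The term $z(\chi)\in\cM^{\rm cl}\otimes\cV_n$ is a Laurent polynomial in the values of $\chi$ at uniformizers above $S$, independent of $\Sigma$ and $\nu$. On each representation in the packet of $\pi$, it is the product of the normalized zeta integrals at $S$ with local factors $z_v$, $v\mid p\infty$, which do not depend on $\chi$.
\end{prop}

\begin{proof}
Iterating $U_p$ shows that the left side depends only on $\Phi$ near $\beta_1=0$. There $\det\beta=\pm\det B\det B^*$, so we may take $\Phi$ supported on invertible matrices. Put $\Phi'=\Xi_p(\det\beta)\Phi$.

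Let $j$ be the Hodge--Tate weight of $\psi\psi^c$, and let $h_1>\dots>h_n$ be the positive weights of $V$ at an embedding. Locally, $P$ is a matrix coefficient of the representation of $\GL_n$ with highest weight $(h_i+i-1-n-j)_i$. Balancedness gives $h_n\geqslant\max(1,1+j)$. So we may take $\Phi$ locally polynomial if $j\geqslant0$, and $\Phi'$ locally polynomial if $j<0$.

Consider the Eisenstein series of scalar weight $2n+|j|$ at $s=j/2$, with the big cell section at $p$ given by the smooth part of $\Phi'$. Its singular coefficients vanish. Its archimedean Whittaker function is a non-zero multiple of $\det(\beta)^{\max(j,0)}\mathbf e(\tr\beta z)$ for $\beta>0$, and is zero for the other non-singular $\beta$ \cite[\S18]{Sh1}. So it is holomorphic. Apply the Maass--Shimura operator attached to the polynomial part of $\Phi$ or $\Phi'$ \cite[\S\S12--13]{Sh2}. The result is a nearly holomorphic form, and setting $\operatorname{Im}(z)^{-1}=0$ in its expansion gives $\cE(f,\Phi)$, up to a constant. This substitution commutes with Hecke operators.

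The restriction to $G_n\times G_n$ lies in a finite-dimensional space of nearly holomorphic forms. Choose one Hecke operator which projects to the generalized eigenspace of $\pi$ both there and on ordinary $p$-adic forms. By \cite{Mok} and strong multiplicity one, the automorphic generalized eigenspace is cuspidal and consists of the packet of $\pi$. Its nearly holomorphic vectors of the given weight are holomorphic. Hence $e_\pi\cK_0$ is the ordinary part of the automorphic projection to this packet.

The doubling identity \cite{PSR} expresses this projection as a product of local zeta integrals. They give the $L$-factor outside $S\cup\Sigma_\nu\cup\{p,\infty\}$, the value $1$ at $\Sigma_\nu$, and a constant at infinity. At $S$ they give the $L$-factor times a Laurent polynomial \cite{Ya}; this $L$-factor is that of the parameter, since $\pi$ is tempered and the gamma factors agree \cite{CZ}.

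Finally let $v\mid p$, and let $P'$ be the smooth part of $\Phi'$ restricted to $\beta_1=\beta_2=0$. For $\chi$ sufficiently ramified, $\widehat{P'}$ is supported on invertible matrices. The section is then a compactly supported function on the big Bruhat cell of $G_n$.

The ordinary projection factors through the Jacquet modules in both variables, by \eqref{e:U}. So the projected zeta integral depends only on the function on $H$ obtained by integrating out the two unipotent coordinates. With the normalized Jacquet module, this function is $\widehat{P'}(y)(\psi\chi|\cdot|^{n/2})(\det y)$. The resulting map $C_c^\infty(H)\to\operatorname{End}(\pi_v^{\ord})$ is equivariant on both sides and independent of $\chi$. It is therefore a constant multiple of integration against $\pi_v^{\ord}$. The functional equation of \cite{GJ} turns this integral into
\[
\pm\prod_{w\mid v}\epsilon(V_w^+\otimes\chi)^{-1}\int P'(B)\,(\psi\chi)(\det B^*)^{-1}\pi_v^{\ord}(B^*)^{-1}\,dB,
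\]
and the last integral does not depend on $\chi$.
\end{proof}

\subsection{Non-vanishing high in the tower}\label{s:prim}
In this subsection and the next we are in the split situation. Put $\bar\cM=\cM/\cM^{\rm cl}$ if this is non-zero, and $\bar\cM=\cM$ otherwise. We shall see that the first case does not occur.

A \emph{datum of index $k$} consists of:
\begin{itemize}
\item fixed Godement sections at $S$;
\item for each $\nu$, $R_\nu$-valued sections at $\Sigma_\nu$, fixed by $G_n(\cO)\times1$;
\item a bounded sequence of invariant functions $P_\nu$ with coefficients in $R_\nu[1/p]$ and a common compact support.
\end{itemize}
The level in the first variable is then independent of $\nu$. For $y\in\B_\Sigma$, the kernels $\X^{2M}e_\pi\cK_k$ define an element of $\bar\cM\otimes\lim\cV_m$. We say that $k$ is \emph{active at $y$} if this element is non-zero for some datum.

\begin{prop}\label{p:prim}
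One can choose $F_0$, and then any prime $q$ split in a suitable number field, and add the places above $q$ to $S$, so that the following holds. For every $b$ there are $\delta$ and $k_0$, independent of $\Sigma\neq\emptyset$, such that at each $y\in\B_\Sigma$ with $\X(y)\neq0$ some $k\leqslant k_0$ is active.
\end{prop}

\begin{proof}
\emph{An auxiliary eigensystem.} Take $\Sigma=\emptyset$ and $k=0$, and specialize $\Xi$ to an algebraic character of large weight. Choose non-zero sections at $S$, one of them supported on the open orbit and lying in a supercuspidal Bernstein component. Each $W_\beta(f_v)(1)$ is the Fourier transform of a non-zero integrable function, so it is non-zero on an open set of $\beta$.

By weak approximation, choose $\beta>0$ in these open sets, integral at $p$, with $B$ invertible and $\beta_2\equiv0$ modulo $p$. Let $P'$ be the characteristic function of a small neighbourhood of $B$. Then the $(\beta_1,\beta_2)$-coefficient of $\cK_0(f,P')$ is a single non-zero term. The part of this kernel with $\beta_2\equiv0\bmod p$ is classical, and cuspidal in the first variable. So some cuspidal $\pi''$ occurs in it.

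Let $F_0$ contain $K$ and trivialize the reduction of $\rho_{\pi''}\otimes\psi$. Choose $q$ split completely in $F_0$, and such that $\chi_0$ is trivial at $\infty$, at $p$, and below $S$. Let $\pi'$ be the twist of $\pi''$ with $\rho_{\pi'}=\rho_{\pi''}\otimes\chi_0$. Its local zeta integrals at $S\cup\{p,\infty\}$ are those of $\pi''$, and its Euler product converges. So $\pi'$ occurs in the kernel for suitable sections above $q$.

Let $\T$ be the closure of the integral Hecke algebra outside $S\cup\{p\}$, acting on $\cV_n$ at this tame level. It is profinite. Let $e_\gm$ be the idempotent of the maximal ideal of $\pi'$. For admissible ultraprimes we have $\PP_v\equiv2^{4n}\pmod\gm$. So all products of the $\PP_v$ are isometries on $e_\gm\cV_n$.

Fix a coefficient in the second variable, with $\beta_2\equiv0\bmod p$, at which $e_\gm\cK_0\neq0$. Denote this coefficient of $\cK_0$ by $\cF(P')$. Anticyclotomic twists multiply it by $\xi\circ\det$ with $\xi\equiv1$, so the vanishing of $e_\gm\cF(P')$ depends only on the cyclotomic variable. Hence there is $k_1\in2(p-1)r_0\Z$ such that $|e_\gm\cF(P')|=c>0$ at the character $\Xi_b\varepsilon^{-k_1/2}$.

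\emph{Multiplication by a theta series.} Let $t$ lie in the closure of the set of all products of operators $\PP_v$ at this character. This closure is compact. Take $s$ large in terms of $c$. Splitting $P'$ into characteristic functions of $H^s$-orbits, we find an orbit $O$ with $|t\cF(\mathbf 1_O)|\geqslant c$. After scaling, $t\cF(\mathbf 1_O)$ reduces to a non-zero element of $A_s$.

Every cusp has a representative in $H^0\times G_n(K_S^+)$, because $S$ generates the class group. So, after shrinking the level at $S$, finitely many translates $\cF_i$ under this group satisfy the hypothesis of Lemma \ref{l:ideal}. They arise in the same way from other orbits and other sections at $S$.

Take a non-zero functional on $\bar\cM$ at this level, compose it with $e_\pi$, and scale it to a functional $\ell$ of norm one. Extend its reduction to $e(\ga_{s_0}\otimes\mathsf V)$. By Lemma \ref{l:ideal} and (I3), there are an index $i$, an integral vector $\mathsf v\in\mathsf V$ and an integral holomorphic cusp form $h$ such that
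\[
\ell\bigl(\Tr(\cF_ih\otimes\mathsf v)\bigr)\neq0\quad\text{in }\bar{\mathbb F}_p .
\]
The weight $k$ of $h$ can be taken large and $p$-adically close to $k_1$.

For $k$ large, $h$ is a theta series $\theta_\phi$ of the hermitian form $1_k$, with $\phi$ unramified outside $S\cup\{p\}$ and of the same level as $h$. Indeed, the convergent doubling integral, with sections supported near the identity at $S$ and $p$, is an invertible operator on cusp forms of this level. The induced representations at finite places are irreducible in this range \cite{KS}. So, by Weil's formula \cite{We}, the Eisenstein series is a theta integral for $1_k$. By strong approximation, the classes of its unitary group have representatives at $S$.

Let $O_i$ be the orbit giving $\cF_i$. Let $P'_{\mathsf v}$ be the $H^s$-invariant function on $O_i$ with value $\mathsf v$ at one point. It differs from $\mathbf 1_{O_i}\otimes\mathsf v$ by much less than $c$. Put
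\[
P=\Tr(P'_{\mathsf v}\otimes\phi_p),
\]
where $\phi_p$ is a function of the last $k$ columns of $B$. Since $H^{s_0}$ acts freely, $P$ extends to an invariant function with coefficients in $R_\nu[1/p]$. At $S$ and at $\Sigma_\nu$ take the sections of Lemma \ref{l:FJ}, starting from $f^\flat$ at $\Sigma_\nu$.

Consider the coefficient of $\cK_k$ at $\diag(\beta_2,1_k)$. Since $x^*x$ is integral on the support of $\phi_p$ and $\beta_2\equiv0$, only non-singular $\beta'$ contribute to it. Suppose that $\prod_{v\in\Sigma_\nu}\PP_v$ is close to $t$. By Lemmas \ref{l:flat}(ii) and \ref{l:FJ}, the value of this coefficient at $(b,0)$ is, after the same scaling, congruent to $\Tr(\cF_ih\otimes\mathsf v)$. So $\ell$ of it is bounded away from zero.

\emph{Uniformity.} By compactness, finitely many $t$ suffice for all $\Sigma$ and $\nu$. This bounds $k$ and the sections at $S$, and gives a uniform lower bound at $(b,0)$. Proposition \ref{p:eis}(i) gives a uniform upper bound for the coefficient in $R_\nu$. So it does not vanish on a polydisc whose radius is independent of $\Sigma$.
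\end{proof}

\subsection{Construction of Selmer classes}
Put $\vartheta=\Xi\Xi^c$ and $V_y=V\otimes\Psi_y$.

\begin{theorem}\label{t:class}
Let $\Sigma$ be ample, and let $y\in\B_\Sigma$ lie outside $\X=0$ and outside a certain subset of codimension $2$. If $\bar\cM\neq\cM$, exclude also a certain proper closed subset. Suppose that $0$ is not active at $y$. Then there is a non-zero limit cohomology class of $\mathbf G_K$, unramified outside $p$ and $\Sigma$, of one of the following types:
\begin{enumerate}
\item with values in $\varrho_y^*(i)$, where $\varrho$ is a constituent of $V$ and $0\leqslant i<k_0$, satisfying Greenberg's condition at $p$;
\item with values in $\vartheta_y^{-1}\varepsilon^i$, where $0<i<2k_0$, trivial at $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: a cuspidal eigenform.} Let $k$ be the least active index. Then $1\leqslant k\leqslant k_0$.

Consider a singular coefficient in the second variable. Use $\GL_m(K)$ and the Iwasawa decomposition to move it to $\diag(\beta_2',0)$, at a point of $G_{m-1}$. This translates the datum by a compact group, which leaves finitely many possibilities at $S$. By Proposition \ref{p:eis}(ii), any sequence of singular coefficients is thus a bounded combination of sequences of coefficients coming from data of index $k-1$. So the singular coefficients tend to zero uniformly.

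Apply a Hecke operator in the first variable to move the kernel into the eigenspace of $\bar\cM$, and then apply a functional. We obtain a bounded sequence $\cF_\nu\in\cV_m^+$ which is not null. Up to errors tending to zero, it is cuspidal and is an eigenvector for the $U_z$ and for the Hecke operators at split places outside $S\cup\Sigma_\nu\cup\{p\}$. By \eqref{e:param}, its Hecke eigenvalues are those of
\begin{equation}\label{e:red}
\Xi_y\otimes\bigl(V_y^*\oplus\cA\oplus\cA'\bigr),\qquad
\cA=\bigoplus_{i=0}^{k-1}\varepsilon^{-i},\qquad
\cA'=\bigoplus_{i=1}^{k}\vartheta_y^{-1}\varepsilon^{i}.
\end{equation}

Suppose that $\bar\cM=\cM$. Then $\cM$ is classical and $\pi_v$-isotypic for $v\in S$, and Proposition \ref{p:local} applies at $v$. Indeed, if $\Psi_w=\Psi_{\bar w}$ identically, then $\alpha\alpha'$ is unitary. Otherwise the two Frobenius elements have independent images, because their cyclotomic components are equal and non-zero. In that case both segments are juxtaposed to segments of $\pi_v$ only in codimension $2$.

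By \cite{SZ} (see \cite[\S3]{Sho}), an irreducible representation of $\GL_{2m}(K_w)$ contains a type with the following property. Every irreducible representation containing the type has the same semisimple inertial parameter, and its monodromy operator lies in the closure of the orbit of the given one. Take the type of \eqref{e:param} at each $v\in S$. By changing the sections at $S$, we may assume that $\cF_\nu$ is isotypic for these types.

Approximate $\cF_\nu$, using (I3), by a holomorphic cusp form of weight $2r$ with $r>2m$, isotypic for the same types. Let $\T_\nu$ be the relevant local factor of the algebra generated by the above operators on that space of cusp forms. It is finite, flat and reduced over $\cO$, by \S\ref{s:aut}. The approximate eigenvalues define homomorphisms $\T_\nu\to\cO_{\C_p}/\varpi_\nu$ with $\varpi_\nu\to0$. So the ultraproduct $\mathbf T$ of the $\T_\nu$ has a homomorphism $\lambda:\mathbf T\to\mathbf C$.

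\emph{Step 2: a lattice.} The ring $\mathbf T$ embeds in the ultraproduct of the algebras $\T_\nu\otimes\bar\Q_p$. Localize the latter at $\ker\lambda$ and take a residue field $\mathbf L$. This is an ultraproduct of copies of $\bar\Q_p$, indexed by classical eigenforms. Their Galois representations give $\rho:\mathbf G_K\to\GL_{2m}(\mathbf L)$, with subspaces $\Fil_w$. Choose a valuation ring $\mathcal D\subset\mathbf L$ dominating the image of $\mathbf T_{\ker\lambda}$.

Let $\rho_\nu$ be the product of the Galois representations of the eigenforms of $\T_\nu$. Its image has a bounded number of topological generators. This is because the residual semisimplification is fixed, its kernel acts through a pro-$p$ group, and the number of ramified places is bounded. The characteristic polynomials have coefficients in $\T_\nu$. By Shirshov's height theorem, the algebra $\T_\nu[\rho_\nu(G_K)]$ is spanned by a bounded number of group elements. Hence
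\begin{equation}\label{e:span}
\rho(g)=\sum_ic_i(g)\rho(g_i),
\end{equation}
a finite sum, where each $c_i:\mathbf G_K\to\mathbf T$ is an ultraproduct of continuous functions.

It follows that a finitely generated $\mathcal D[\mathbf G_K]$-submodule of $\rho$ is finitely generated over $\mathcal D$, hence free. Reduce such a lattice, and extend scalars to a field containing $\mathbf C$ compatibly with $\lambda$. By \eqref{e:span}, the matrix entries of the reduction are linear combinations of the limit cochains $\lambda\circ c_i$. The semisimplified reduction of $\rho$ is \eqref{e:red}, which is multiplicity free. From now on we twist all reductions by $\Xi_y^{-1}$.

\emph{Step 3: the filtration at $p$.} By \eqref{e:U} and \eqref{e:fil}, the reduction of $\Fil_w$ has determinant $\det(V_y^*)_w^+\cdot\det\cA$. Suppose that its local constituents include a total dimension $d$ from $V_y^*$ and $d'$ from $\cA'$. Then $d+d'\geqslant n$, and the restriction of $\Psi_y^{d+d'-n}(\Psi_y^c)^{d'}$ to $G_{K_w}$ lies in a fixed finite set.

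By ampleness, outside codimension $2$ this forces $d'=0$ and $d=n$. Comparing Hodge--Tate weights then shows that the constituents are those of $(V_y^*)^+_w\oplus\cA$. Again outside codimension $2$, none of them occurs in $V_y^*/(V_y^*)_w^+\oplus\cA'$.

\emph{Step 4: an extension.} Choose an element of $\mathcal D[\mathbf G_K]$ which acts on the semisimplified reduction as the projector onto the trivial character in $\cA$. Let $x$ be an eigenvector for its unique unit eigenvalue, and put $L=\mathcal D[\mathbf G_K]x$. The only irreducible quotient of the reduction $\bar L$ is the trivial character.

We claim that $\bar L$ has a constituent outside $\cA$. If not, then $L\subset\Fil_w$ for every $w\mid p$, by Step 3. Stability under finitely many generators is a first order condition. So some classical $\rho_{\pi_1}$ of weight $2r$ has a non-zero subrepresentation contained in every $\Fil_w$. All its Hodge--Tate weights are at least $r+1-m$. Its determinant then shows that its average Frobenius weight is at most $-2(r+1-m)<-2m$, which is impossible.

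Take a composition series of $\bar L$. Whenever a constituent outside $\cA$ lies directly below one in $\cA$ and the corresponding subquotient splits, interchange the two. If this were always possible, we would reach a series whose top is outside $\cA$. So $\bar L$ has a non-split subquotient
\[
0\longrightarrow J\longrightarrow\widetilde J\longrightarrow\varepsilon^{-i}\longrightarrow0,
\]
where $0\leqslant i<k$ and $J$ is a constituent of $V_y^*$ or of $\cA'$.

\emph{Step 5: local conditions.} At $w\mid p$, the subspace of $\widetilde J$ induced by $\Fil_w$ surjects onto $\varepsilon^{-i}$, by Step 3. It meets $J$ in $J_w^+$ if $J\subset V_y^*$, and in $0$ if $J\subset\cA'$. These are the required conditions.

Let $w$ lie above $S$, and suppose that $\bar\cM=\cM$. By the choice of types, inertia acts on $\rho$ through a fixed finite group and a monodromy operator whose rank is at most the rank on $V^*$. Ranks cannot increase under reduction, and they are superadditive in exact sequences. Since $V_y^*$ already accounts for the full rank, the ranks on $\widetilde J$ and on $J$ are equal. So the kernel of monodromy surjects onto $\varepsilon^{-i}$, and the extension splits on inertia. If $\bar\cM\neq\cM$, we instead exclude the proper closed set where some local $H^1$ at $S$ is non-zero.

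Finally, expand the cocycle of $\widetilde J$ in a basis of the coefficient field over $\mathbf C$. The components are limit cocycles satisfying the local conditions, and one of them is not a coboundary.
\end{proof}

By Shapiro's lemma, these classes give Selmer classes for finitely many data. They are the $\varrho^*(i)\otimes\chi$ over $F$, with $\chi$ a character of $\mathrm{Gal}(K/F)$, together with data of the second kind over $F^+$.

\begin{corollary}\label{c:nondeg}
For $K$ as in Lemma \ref{l:aux}(ii), we have $\cM=\cM^{\rm cl}$, and the factors $z_v$ of Proposition \ref{p:double} are non-zero for a suitable $P$.
\end{corollary}
\begin{proof}
We first reduce an arbitrary datum of index $0$ to those of Proposition \ref{p:double}. At $\Sigma_\nu$ we use Lemma \ref{l:flat}(i). At $p$, any $P$ is a bounded combination of finitely many translates, in the second variable, of the functions considered there. Such a translation also changes the support in $\beta_2$. This does not affect norms: by \eqref{e:U}, $e_\pi\cK_0$ is ordinary in the second variable, so its norm is attained on coefficients with $\beta_2$ near zero.

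If either assertion failed, then $0$ would never be active. Theorem \ref{t:class} would produce a Selmer class at a general point of $\B_\Sigma$ for every ample $\Sigma$. This contradicts Corollary \ref{c:good}.
\end{proof}

\subsection{$p$-adic $L$-functions with tame level}\label{s:tame}
We return to $F$. We say that $V$ \emph{has a tame $p$-adic $L$-function} if, for every $\Sigma$, there is a bounded sequence $\cL_{\Sigma,\nu}\in R_\nu[1/p]$ such that:
\begin{enumerate}
\item[(L1)] there are units $u_\nu\in R_\nu^\times$ with $\cL_{\Sigma,\nu}(\chi)=u_\nu(\chi)\sL(V\otimes\chi)$, for all $\chi$ of finite order which are sufficiently ramified above $p$ and satisfy $\X(\chi)\neq0$;
\item[(L2)] the limits $\cL_\Sigma$ satisfy (R1).
\end{enumerate}
For $\Sigma=\emptyset$ we require $u_\nu=1$, and write $\cL_V$ for the resulting function.

\begin{prop}\label{p:tame}
This holds in each of the following cases, and for the twists of $V$ by quadratic characters of $F^+$ split above $p$:
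\emph{(i)} $V$ is balanced and realized over $F$;
\emph{(ii)} $V$ is as in Theorem \ref{A}, with $N=1$;
\emph{(iii)} $V$ is as in Theorem \ref{B}.
\end{prop}

\begin{proof}
(i) Apply Propositions \ref{p:eis}(i) and \ref{p:double} with $K=F$. The factors $z_v$ are non-zero, because they also occur over the field of Lemma \ref{l:aux}(ii), where Corollary \ref{c:nondeg} applies. By \cite{Ya}, finitely many normalized zeta integrals at $S$ add up to $1$. Remove $u$ and apply suitable functionals, independent of $\nu$. We obtain bounded elements interpolating $\sL^{\Sigma_\nu}(V\otimes\chi)$ for all characters of $\Delta_\nu$. The norms of the $w_\nu$ tend to $1$, so the omitted Euler factors tend to unit multiples of the $\PP_\gw$.

(ii) This is Katz's construction \cite{Katz,HT}, which is the doubling method for $\mathrm U(1)\times\mathrm U(1)\subset\mathrm U(1,1)$; see also \cite{EHLS}. It evaluates the series \eqref{e:eis}, for $n=0$ and $M=1$, at ordinary CM points. Evaluation is a bounded functional, and for a fixed weight it agrees with the complex evaluation up to a period. We keep Katz's sections at $p$ and $\infty$. At $S$ we take good sections attaining the $L$-factor. At $\Sigma_\nu$ we take the characteristic function of the units on the open orbit; it is integral, has zeta integral $1$, and does not increase the level in the variable over which we sum. The result again interpolates $\sL^{\Sigma_\nu}$.

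(iii) In \cite[\S2]{DJR}, multiply the element $\xi t_p^\beta$ defining the automorphic symbol by $\left(\begin{smallmatrix}1&\varpi_w^{-1}\\&1\end{smallmatrix}\right)$ for each $w\in\Sigma_\nu$. Replace the level of the cycle at $w$ by the pairs $(h_1,h_2)\in\GL_n(\cO_w)^2$ with $h_1\equiv h_2\bmod\varpi_w$. The cohomology class is unchanged, and the proof of the distribution relation involves only the places above $p$. We therefore obtain an integral measure on the ray class group of conductor $p^\infty\prod w$.

Its interpolation formula is that of \cite{DJR}, in the corrected form of \cite[Thm.~A]{BDW}, except that the local $L$-factor at $w$ is replaced by the integral $Z(\chi_w)$ of Lemma \ref{l:shalika}. For fixed $j$ and $a$, the archimedean factor is a non-zero constant. The lemma gives (L1) and (L2).
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{t:main}
In each case of Proposition \ref{p:tame}, $\cL_V$ is a non-zero constant times a unit of $\cO_{\C_p}[[\Gamma]]$ times $D_V$.
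\end{theorem}

\begin{proof}
In cases (i) and (iii), put $V_1=V_2=V'=V$. In case (ii), choose balanced representations $V_i=V\oplus\chi_i$ such that $V'=V\oplus\chi_1\oplus\chi_2$ has distinct weights. Choose fields $K_1$ for $V_1$ and $K_2$ for $V_2^*$ by Lemma \ref{l:aux}(ii), ramified at different new primes. Choose $F_0$ and $q$ as in Proposition \ref{p:prim}, for both fields at once. Fix $b$. We verify (R2) for the functions $\cL_\Sigma$ attached to $V$.

The $L$-function of $V_1$ over $K_1$ is the product of that of $V$ with $L$-functions covered by Proposition \ref{p:tame}. Compare (L1) with Proposition \ref{p:double}, and use the reduction in the proof of Corollary \ref{c:nondeg}. For every datum of index $0$, the kernel $e_\pi\cK_0$ times a fixed power of $\X$ is then a bounded multiple of $\cL_{\Sigma,\nu}$. So $0$ is not active at a zero $y$ of $\cL_\Sigma$ with $\X(y)\neq0$. Outside codimension $2$, Theorem \ref{t:class} gives $s_W(y)>0$ for some $W$ in a finite set $\cW_1$, whose members of the first kind are
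\[
\varrho^*(i)\otimes\chi,\qquad\varrho\subset V_1,\quad 0\leqslant i<k_0,\quad\chi\text{ a character of }\mathrm{Gal}(K_1/F).
\]

By the functional equation, $\sL(V_2^*\otimes\chi^{-1})$ and $\sL(V_2\otimes\chi)$ differ by a constant, a sign and the epsilon factors away from $p$. Where $\X(\chi)\neq0$, this ratio is interpolated by a fixed constant times a unit of $R_\nu$. The same argument therefore applies to $V_2^*$ and $\Psi^{-1}$ over $K_2$. Dualizing by (S2), we get a second set $\cW_2$, whose members of the first kind are
\[
\varrho^*(-i)\otimes\chi,\qquad\varrho\subset V_2,\quad 0\leqslant i<k_0,\quad\chi\text{ a character of }\mathrm{Gal}(K_2/F).
\]

The two displayed lists meet exactly in $\cW_0$. By Theorem \ref{t:rigid}, $\cL_V$ and $D_V$ generate the same ideal at $b$. Since $b$ is arbitrary, either both are zero or their ratio is analytic and nowhere vanishing on the open unit polydisc. Such a function has constant absolute value, so it is a constant times a unit.
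\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Theorem \ref{B} is case (iii), since the measure of \cite{DJR} has coefficients in $\cO$.

For Theorem \ref{A}, choose $V^\sharp=V\oplus\bigoplus\chi_i$ balanced and realized, by Lemma \ref{l:aux}(i). Each $\cL_{\chi_i}$ is non-zero, because Katz's measure also interpolates values in the range of absolute convergence. Put
\[
\cL_V=\cL_{V^\sharp}\Big/\prod_i\cL_{\chi_i}.
\]
We have $D_{V^\sharp}=D_V\prod D_{\chi_i}$. Cases (i) and (ii) therefore show that $\cL_V$ is a non-zero constant times a unit times $D_V$. In particular it is bounded. It has the interpolation property at all sufficiently ramified $\chi$ where no $\cL_{\chi_i}$ vanishes, and these characters are Zariski dense.
\end{proof}

\subsection{Variations}\label{s:var}

\begin{corollary}[Bloch--Kato in rank zero]
In Theorem \ref{B}, suppose that $\Pi$ is unitary. For every finite order character $\chi$ of $\Gamma$,
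\[
L(V\otimes\chi,0)\neq0\iff H^1_f(F,V^*\otimes\chi^{-1})=0 .
\]
\end{corollary}
\begin{proof}
The weight of $V$ is odd. So no crystalline Frobenius eigenvalue at $w\mid p$ is a root of unity times an integral power of the norm of $w$. Hence the modified Euler factors in \cite[Thm.~A]{BDW}, which covers unramified characters as well, do not vanish. For the same reason, $H^1$ of the Selmer complex at $\chi$ is the Bloch--Kato group. It vanishes exactly when $D_V(\chi)\neq0$.
\end{proof}

\begin{corollary}[Non-vanishing with one critical point]
In Theorem \ref{B}, there is a character $\eta$ of $p$-power order and conductor prime to $p$ such that $L(V\otimes\eta\chi,0)\neq0$ for all but finitely many finite order characters $\chi$ of $\Gamma$.
\end{corollary}
\begin{proof}
For a good $\Sigma$ we have $\X\cL_\Sigma\neq0$, by (R2). So $\X\cL_{\Sigma,\nu}\neq0$ for some $\nu$, and it stays non-zero at some character $\eta$ of $\Delta_\nu$. Now apply (L1) and the Weierstrass preparation theorem.
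\end{proof}

\begin{small}
\begin{thebibliography}{99}
\bibitem{BLM} I. Badulescu, E. Lapid, A. M\'inguez, \emph{Une condition suffisante pour l'irr\'eductibilit\'e d'une induite parabolique de $\GL(m,D)$}, Ann. Inst. Fourier 63 (2013).
\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem{BDW} D. Barrera Salazar, M. Dimitrov, C. Williams, \emph{On $p$-adic $L$-functions for $\GL_{2n}$ in finite slope Shalika families}, arXiv:2103.10907.
\bibitem{Bo} F. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris 290 (1980).
\bibitem{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{CZ} R. Chen, J. Zou, \emph{Local Langlands correspondence for unitary groups via theta lifts}, Represent. Theory 25 (2021).
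\bibitem{DR} P. Deligne, K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).
\bibitem{DJR} M. Dimitrov, F. Januszewski, A. Raghuram, \emph{$L$-functions of $\GL_{2n}$: $p$-adic properties and non-vanishing of twists}, Compos. Math. 156 (2020).
\bibitem{EHLS} E. Eischen, M. Harris, J.-S. Li, C. Skinner, \emph{$p$-adic $L$-functions for unitary groups}, Forum Math. Pi 8 (2020).
\bibitem{GGP} W. T. Gan, B. Gross, D. Prasad, \emph{Restrictions of representations of classical groups: examples}, Ast\'erisque 346 (2012).
\bibitem{PSR} S. Gelbart, I. Piatetski-Shapiro, S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. 1254.
\bibitem{GJ} R. Godement, H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260.
\bibitem{Gr} R. Greenberg, \emph{Iwasawa theory and $p$-adic deformations of motives}, Proc. Sympos. Pure Math. 55 (1994).
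\bibitem{HKS} M. Harris, S. Kudla, W. Sweet, \emph{Theta dichotomy for unitary groups}, J. Amer. Math. Soc. 9 (1996).
\bibitem{Hi} H. Hida, \emph{$p$-adic automorphic forms on Shimura varieties}, Springer, 2004.
\bibitem{HT} H. Hida, J. Tilouine, \emph{Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).
\bibitem{Hs} M.-L. Hsieh, \emph{Eisenstein congruence on unitary groups and Iwasawa main conjectures for CM fields}, J. Amer. Math. Soc. 27 (2014).
\bibitem{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem{Katz} N. Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).
\bibitem{KS} S. Kudla, W. Sweet, \emph{Degenerate principal series representations for $\mathrm U(n,n)$}, Israel J. Math. 98 (1997).
\bibitem{Lan} K.-W. Lan, \emph{Compactifications of PEL-type Shimura varieties and Kuga families with ordinary loci}, World Scientific, 2018.
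\bibitem{LZ} D. Loeffler, S. Zerbes, \emph{On the Bloch--Kato conjecture for the symmetric cube}, arXiv:2005.04786.
\bibitem{MR} B. Mazur, K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).
\bibitem{Mi} A. M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem{Mu} S. Mundy, \emph{Degeneration of monodromy in the theory of Eisenstein congruences for classical groups}, arXiv:2609.04703.
\bibitem{Ne} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem{NT} J. Newton, J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).
\bibitem{Notes} \emph{Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.
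\bibitem{Pe} H. Peng, \emph{On the Beilinson--Bloch--Kato conjecture for polarized motives}, arXiv:2509.18615.
\bibitem{RY} M. Radziwi\l\l, L. Yang, \emph{Non-vanishing of twists of $\GL_4(\A_\Q)$ $L$-functions}, preprint, 2023.
\bibitem{Ri} K. Ribet, \emph{A modular construction of unramified $p$-extensions of $\Q(\mu_p)$}, Invent. Math. 34 (1976).
\bibitem{Ru} K. Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. 103 (1991).
\bibitem{SK} R. Sakamoto, M. Kurihara, \emph{Rigidity of Euler systems}, arXiv:2612.45767.
\bibitem{SZ} P. Schneider, E.-W. Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. 517 (1999).
\bibitem{Sh1} G. Shimura, \emph{Euler products and Eisenstein series}, Amer. Math. Soc., 1997.
\bibitem{Sh2} G. Shimura, \emph{Arithmeticity in the theory of automorphic forms}, Amer. Math. Soc., 2000.
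\bibitem{Sho} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. 167 (2018).
\bibitem{SU} C. Skinner, E. Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. 195 (2014).
\bibitem{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
\bibitem{Ta} N. Takeda, \emph{Congruences between Klingen--Eisenstein series and cusp forms on $\mathrm U_{n,n}$}, arXiv:2603.08626.
\bibitem{Wa} X. Wan, \emph{Iwasawa theory for $\mathrm U(r,s)$, Bloch--Kato conjecture and functional equation}, arXiv:1908.07205.
\bibitem{We} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).
\bibitem{Ya} S. Yamana, \emph{$L$-functions and theta correspondence for classical groups}, Invent. Math. 196 (2014).
\end{thebibliography}
\end{small}

\end{document}
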